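# Murphy's law fails for moduli of Fano and Calabi–Yau varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Kuranishi space of a klt Fano variety, or of a Calabi–Yau variety with canonical singularities, is klt and ℚ-factorial wherever it is normal. We also prove that the K-moduli space of Fano varieties is locally of klt type wherever it is normal. Hence Vakil's Murphy's law fails for K-moduli, even up to retraction. This answers a question of Petracci.

## 1. Introduction

We work over ℂ. Schemes are of finite type and varieties are integral.

A *Fano variety* is a projective klt variety with $-K_X$ ample. Let $\mathcal F$ be the stack of families of Fano varieties satisfying Kollár's condition: all $\omega^{[i]}$ are flat and commute with base change. The K-moduli stack is an open substack of $\mathcal F$. For fixed dimension and volume it has a projective good moduli space $M$ [X].

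A *Calabi–Yau variety* is a projective variety with canonical singularities, $\omega_X\cong\mathcal O_X$ and $H^1(\mathcal O_X)=H^2(\mathcal O_X)=0$. Let $\mathcal C$ be the stack of their flat families.

If a scheme $U$ is smooth over $\mathcal F$ or $\mathcal C$, its germ at a point is the Kuranishi space of the corresponding variety times a smooth germ.

A *singularity type* is a class of pointed schemes under the equivalence relation generated by smooth morphisms. A moduli space satisfies *Murphy's law* if every singularity type defined over ℤ appears on it [V]. It does so *up to retraction* if each such type has a representative that is a retract of an open subset [J]. For stacks one uses smooth charts. Petracci [P, §1.2] raised the question of whether K-moduli satisfy Murphy's law, and also discussed the version up to retraction.

### Previous results

Many pathologies are known.

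- Gross [G] found Calabi–Yau varieties with reducible Kuranishi space.
- Kaloghiros and Petracci [KP] found reducible and non-reduced points of K-moduli.
- Petracci [P] showed that the number of local branches is unbounded in each dimension at least 3.
- Petracci and Villa [PV] recently found non-reduced points in the K-stable locus.

In the other direction, Fano varieties are unobstructed under assumptions on their dimension or singularities [HP, Sa, FL, T]. Braun, Greb, Langlois and Moraga [BGLM] proved that reductive quotients preserve klt type, so $M$ is of klt type at unobstructed points. Petracci [P] showed that Murphy's law fails for deformations of isolated ℚ-Gorenstein toric singularities. I know of no earlier restriction that applies to arbitrary obstructed Fano or Calabi–Yau varieties.

### New results

Call a morphism $\nu:W\to T$ from a normal variety to a scheme a *branch* if it is generically étale and is unramified outside a closed subset of codimension at least 2. One example is an irreducible open subset of the normal locus of $T$. Another is the normalization of a generically reduced component of $T$, with the divisorial part of its ramification locus removed.

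**Theorem A.** *Let $U$ be a scheme smooth over $\mathcal F$ or $\mathcal C$. Let $W\to U\to T$ be morphisms whose composite is a branch. Then $W$ is klt and ℚ-factorial.*

**Theorem B.** *Let $W\to M\to T$ be morphisms whose composite is a branch. Then, Zariski locally on $W$, there is an effective ℚ-divisor $\Delta$ with $(W,\Delta)$ klt. In particular $W$ has rational singularities.*

Taking the second map to be the identity gives statements about all branches of $U$ and $M$. Taking the composite to be the identity gives statements about all normal retracts. Theorem B assumes nothing about the stack above $M$, which may be non-reduced.

**Corollary C.** *The singularity type of $x^3+y^3+z^3=0$ does not appear, even up to retraction, on $\mathcal F$, on $\mathcal C$, or on any K-moduli stack or K-moduli space. So Murphy's law fails for all of them, even when all dimensions are taken together. Moreover, the type of the node $xy=zw$ does not appear on $\mathcal F$ or $\mathcal C$.*

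By the examples above, normality is not automatic. I do not know whether the theorems extend to the whole normalization of every component.

### Method and related work

G. and M. Kapustka [KK, §3] use openness of universality to identify the tangent spaces along components of a singular Kuranishi space with Hodge spaces of the nearby fibres. They read off Hodge numbers from a known Kuranishi space. Our proof involves a similar identification: we extend it across the degenerate fibres, and let the positivity of Hodge bundles constrain an unknown Kuranishi space. As in [KK, §4], Fano varieties enter through covers branched along pluri-anticanonical divisors.

Our positivity statement is an algebraic form of the lower bound on Weil–Petersson curvature given by Strominger's formula (see [LS]). Lemma 3.4(ii) is a version of Wang's finite distance theorem [Wa]. The valuations of forms in §4 are the weight functions of [MN].

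## 2. A factorization property

**Definition.** A scheme $U$ has property (★) if the following holds. For every affine variety $B$ and every morphism $\mu:B\to U$, there are

- a smooth variety $S$ and a projective, surjective, generically finite morphism $\rho:S\to B$,
- a vector bundle $\mathcal G$ on $S$ whose dual is nef on every complete curve in $S$,
- homomorphisms
$$(\mu\rho)^*\Omega_U\xrightarrow{\ a\ }\mathcal G\xrightarrow{\ b\ }\Omega_S$$
whose composite is the pull-back of differentials.

We may always replace $S$ by a smooth blow-up. We say that $U$ is (★) *at $u$* if an étale neighbourhood of $u$ has (★). We say that $U$ is *locally* (★) if this holds at every closed point.

**Lemma 2.1.** *Being (★) at a point depends only on the singularity type.*

*Proof.* Property (★) passes to étale schemes over $U$. It passes to $U\times\mathbb A^1$ by using $\mathcal G\oplus\mathcal O_S$. So it ascends along smooth morphisms.

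Conversely, let $U'\to U$ be smooth, where $U'$ has (★). Étale locally there is a section $i$ through the given point. The composite $\Omega_U\to i^*\Omega_{U'}\to\Omega_U$ is the identity, so the data for $i\mu$ give data for $\mu$. ∎

**Theorem 2.2.** *Every scheme smooth over $\mathcal F$ or $\mathcal C$ is locally (★).*

Section 3 proves this theorem. Sections 4 and 5 derive consequences of (★).

## 3. Proof of Theorem 2.2

### 3.1. Passing to pairs

Let $X$ be Fano or Calabi–Yau of dimension $n$. In the Calabi–Yau case put $m=1$, $D=0$ and $\mathcal P=\mathcal C$.

In the Fano case choose $m\ge2$ with $-mK_X$ very ample. Let $\mathcal P$ be the stack of Fano varieties $X'$ with $mK_{X'}$ Cartier, together with a reduced divisor $D'\in|-mK_{X'}|$ such that $(X',\frac1mD')$ is klt. By Kawamata–Viehweg vanishing, $\mathcal P$ is open in a projective bundle over an open substack of $\mathcal F$. By Bertini's theorem it contains a pair $(X,D)$.

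The stack $\mathcal P$ is Deligne–Mumford. To see this, take any pair $(X',D')$ in it, with $D'$ defined by $s\in H^0(-mK_{X'})$. The group $\operatorname{Aut}^0(X',D')$ is linear because $H^1(\mathcal O_{X'})=0$. It rescales the finite measure $|s|^{-2/m}$, and therefore preserves it. By Poincaré recurrence it contains neither $\mathbb G_a$ nor $\mathbb G_m$, so it is trivial.

Choose an étale chart $U=\operatorname{Spec}A\to\mathcal P$ through $(X,D)$. By Lemma 2.1 it suffices to prove (★) for $U$. We may assume that the family $f:\mathcal X\to U$ is projective and that its divisor $\mathcal D$ is defined by a section $s$ of $\omega_{\mathcal X/U}^{[-m]}$.

Let $\epsilon:\mathfrak X\to\mathcal X$ be the canonical covering stack. Locally it is $[\tilde X/\boldsymbol\mu_m]$, where $\tilde X$ is the cyclic cover defined by a trivialization of $\omega_{\mathcal X/U}^{[m]}$. It is flat and Gorenstein over $U$, and $\epsilon_*$ is exact. Write $\omega=\omega_{\mathfrak X/U}$, and use $f$ also for $\mathfrak X\to U$.

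Deformations satisfying Kollár's condition are the flat deformations of $\mathfrak X$ [AH, Theorem 5.3.6]. Since the fibres have $H^1(\mathcal O)=0$, deformations in $\mathcal P$ are the flat deformations of the pair $(\mathfrak X,\epsilon^*\mathcal D)$.

### 3.2. Differentials on $U$ are cohomology classes

On a chart $\tilde X$, choose a generator $\sigma$ of $\omega$ and write $s=h\sigma^{-m}$. Define
$$\Omega^{\log}=(\Omega_{\tilde X/U}\oplus\mathcal O e)/(dh-he).$$
These sheaves glue on $\mathfrak X$, with $e$ replaced by $e+du/u$ when $h$ is replaced by $uh$. Define $\Omega^{\log}_{\rm abs}$ in the same way from $\Omega_{\tilde X/\mathbb C}$. There is an exact sequence
$$0\to f^*\Omega_U\to\Omega^{\log}_{\rm abs}\to\Omega^{\log}\to0.\tag{1}$$
For exactness on the left, let $J$ be any finite $A$-module. The associated points of $f^*J$ are generic points of fibres, and at these points $f$ is smooth and $h$ is a unit.

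Put $H=H^{n-1}(\mathfrak X,\Omega^{\log}\otimes\omega)$. Tensor (1) with $\omega$. The connecting map, followed by the trace, gives $\kappa:H\to\Omega_A$.

**Lemma 3.1.** *The map $\kappa$ is an isomorphism.*

*Proof.* Let $J$ be a finite $A$-module. Deformations of the pair over $\operatorname{Spec}(A\oplus J)$ are classified by $\operatorname{Ext}^1(\Omega^{\log},f^*J)$, as follows. A deformation $\mathfrak X'$ gives the extension $\Omega^{\log}_{\mathfrak X'/U}|_{\mathfrak X}$, which is exact on the left for the reason just given. An extension $\mathcal E$ gives the sheaf of rings $\mathcal O\times_{\Omega^{\log}}\mathcal E$, with divisor defined by $(h,h\tilde e)$ for a local lift $\tilde e$ of $e$. These constructions are mutually inverse.

Infinitesimal automorphisms are given by $\operatorname{Hom}(\Omega^{\log},f^*J)$. This group vanishes because $\mathcal P$ is Deligne–Mumford.

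Since $U\to\mathcal P$ is étale, the Kodaira–Spencer map
$$\operatorname{Hom}_A(\Omega_A,J)\to\operatorname{Ext}^1(\Omega^{\log},f^*J)$$
is bijective. Up to sign, it is given by pushing out (1).

For coherent $\mathcal N$ on $\mathfrak X$, Grothendieck duality gives
$$R\operatorname{Hom}(\mathcal N,\omega\otimes f^*J[n])=R\operatorname{Hom}_A(R\Gamma(\mathcal N),J).$$
This is duality for the projective Cohen–Macaulay morphism $\mathcal X\to U$, combined with the invariant part of duality for the finite maps $\tilde X\to\mathcal X$.

Take $\mathcal N=\Omega^{\log}\otimes\omega$. The vanishing of $\operatorname{Hom}(\Omega^{\log},f^*J)$ for all $J$ gives $H^n(\mathcal N)=0$. Hence $\operatorname{Ext}^1(\Omega^{\log},f^*J)=\operatorname{Hom}_A(H,J)$. The Kodaira–Spencer map becomes composition with $\pm\kappa$. It is bijective for every $J$, so $\kappa$ is an isomorphism. ∎

### 3.3. The cyclic cover

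Let $\mathcal Y=\operatorname{Spec}_{\mathcal X}\bigoplus_{i=0}^{m-1}\omega_{\mathcal X/U}^{[i]}$ be the cyclic cover defined by $s$. Locally it is the quotient of $\tilde Y=\{y^m=h\}\subset\tilde X\times\mathbb A^1$ by $\boldsymbol\mu_m$, where $y$ transforms like $\sigma$. Its fibres over $U$ are integral. The deck group $\Gamma\cong\mathbb Z/m$ acts by scaling $y$.

The relative rational $n$-form $\varpi=\sigma/y$ is globally defined. Let $\chi$ be the character by which $\Gamma$ acts on it.

**Lemma 3.2.** *If $Y'$ is an equivariant resolution of a fibre $Y_u$, then $H^0(Y',\Omega^n)_\chi=\mathbb C\varpi$.*

*Proof.* By the klt condition, $\int|\varpi|^2=m\int_{X_u}|s|^{-2/m}$ is finite. So $\varpi$ is holomorphic on $Y'$. Any other form of character $\chi$ is $\phi\varpi$ with $\phi\in\mathbb C(X_u)$.

Over the generic point of a prime divisor not contained in $D_u$, the cover is étale and $\varpi$ has order 0. Over a component of $D_u$, the ramification index is $m$ and $\varpi$ has order $m-2$. So $\phi$ has no poles, and is constant. ∎

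Define a map from $\Omega^{\log}_{\rm abs}\otimes\omega$ to Kähler differentials on $\tilde Y$ by
$$\alpha\otimes\sigma\mapsto y\alpha,\qquad e\otimes\sigma\mapsto m\,dy.\tag{2}$$
It respects the relation $dh=he$ and does not depend on $\sigma$.

**Lemma 3.3.** *Let $V$ be a smooth variety with a morphism to $\mathcal Y$. Suppose its image in $\mathcal X$ meets the smooth locus of $f$. Then (2) sends local sections of $\epsilon_*(\Omega^{\log}_{\rm abs}\otimes\omega)$ to regular 1-forms on $V$.*

*Proof.* Over the smooth locus of $f$ the map $\epsilon$ is an isomorphism, so we obtain a rational form on $V$. It becomes regular on the smooth locus of a finite cover of $V$ that maps to $\tilde Y$. In characteristic zero, a 1-form with a pole along a divisor still has a pole after a finite cover. ∎

Now fix $\mu:B\to U$. Over a smooth dense open subset $B^\circ$, choose a $\Gamma$-equivariant projective simultaneous resolution $g:\mathcal Y'\to B^\circ$ of the pull-back of $\mathcal Y$.

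Consider the polarizable variation of Hodge structure $\mathbb V=R^ng_*\mathbb Q$. Its Hodge bundles are $E^p=R^{n-p}g_*\Omega^p_{\mathcal Y'/B^\circ}$, and its Higgs field is $\theta:E^p\to E^{p-1}\otimes\Omega_{B^\circ}$. Cup product pairs $E^p_\chi$ perfectly with $E^{n-p}_{\bar\chi}$. By Lemma 3.2, $E^n_\chi$ and $E^0_{\bar\chi}$ have rank one.

By Lemma 3.3, (2) maps the sequence $\epsilon_*((1)\otimes\omega)$ to
$$0\to g^*\Omega_{B^\circ}\to\Omega_{\mathcal Y'}\to\Omega_{\mathcal Y'/B^\circ}\to0.$$
Taking cohomology and using $\kappa^{-1}$ gives
$$a:\mu^*\Omega_U|_{B^\circ}\to E^1_{\bar\chi}.$$

The connecting map of the last sequence is $\theta$, up to sign. On the left-hand terms, (2) sends a section $\tau$ of $\omega_{\mathcal X/U}$ to the function $\tau/\varpi$. Multiplying by $\varpi$ recovers the pull-back of $\tau$, and pull-back multiplies traces by the degree $m$. So, for a nonzero constant $c_0$, the map
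$$b:E^1_{\bar\chi}\to\Omega_{B^\circ},\qquad b(x)=c_0\langle\theta x,\varpi\rangle,$$
has the property that $ba$ is the pull-back of differentials.

### 3.4. Extension across the degenerate fibres

Choose a projective compactification $\bar B$ of $B$. By resolution, the monodromy theorem and Kawamata's covering lemma, there is a generically finite surjection $\bar S\to\bar B$ with the following properties. The variety $\bar S$ is smooth and projective. The complement $\Sigma$ of the preimage of $B^\circ$ is a simple normal crossing divisor. The local monodromies of $\mathbb V$ along $\Sigma$ are unipotent.

Let $\rho:S\to B$ be the restriction over $B$. Let $\bar E^p$ be the graded pieces of Deligne's canonical extension on $\bar S$. They are algebraic, and their formation commutes with duals, exterior powers and pull-back to curves not contained in $\Sigma$. We use three standard facts about polarized variations of weight $n$ with unipotent local monodromy.

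**(H1)** [Sch] Over a disc, the central fibre of the canonical extension carries a limit mixed Hodge structure $(F,\mathsf W)$. The residue $N$ of the connection maps $F^p$ to $F^{p-1}$ and $\mathsf W_l$ to $\mathsf W_{l-2}$. A section $x$ with $x(0)\in\mathsf W_l\setminus\mathsf W_{l-1}$ has Hodge norm $\|x(t)\|^2\asymp|\log|t||^{l-n}$.

**(H2)** [St] For a projective semistable family $\tilde g:V\to C$ over a curve, $\bar E^p=R^{n-p}\tilde g_*\Omega^p_{V/C}(\log)$.

**(H3)** [Z], [B, Theorem 1.2 and Remarks 1.6] A subbundle of $\bigoplus\bar E^p$ killed by $\theta$ has nef dual.

**Lemma 3.4.** *On $S$ the following hold.*

(i) *$\varpi$ is a nowhere vanishing section of $\bar E^n_\chi$.*

(ii) *$b$ extends to $\bar E^1_{\bar\chi}\to\Omega_S$, with no logarithmic poles.*

(iii) *$a$ extends to $(\mu\rho)^*\Omega_U\to\bar E^1_{\bar\chi}$.*

*Proof.* These statements concern orders of rational sections along the components of $\Sigma\cap S$. We may check them on a smooth curve $C$ meeting such a component transversally at a general point $0$. Let $t$ be a parameter at $0$. Since $C$ maps to $U$, we have a family $(\mathcal X_C,\frac1m\mathcal D_C)$ with klt central fibre.

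*Step 1: the norm $\|\varpi_t\|^2=m\int_{X_t}|s|^{-2/m}$ is bounded above and away from zero.* The lower bound follows by integrating near a general point of $X_0$.

For the upper bound, the pair $(\mathcal X_C,X_0+\frac1m\mathcal D_C)$ is plt near $X_0$ by inversion of adjunction [KM, 5.50]. Take a log resolution, and cover its central fibre by finitely many polydiscs on which
$$t=\prod z_i^{b_i},\qquad \left|\tfrac{dt}{t}\wedge s^{-1/m}\right|^2\asymp\prod|z_i|^{2a_i-2}\,dV.$$
Here $a_i>0$, except that $a_i=0$ for the strict transform of $X_0$. Choose $j$ with $b_j>0$, taking that strict transform if it occurs in the polydisc.

On the fibre over $t$, the projection forgetting $z_j$ has degree at most $b_j$. In the remaining coordinates the fibre measure has density comparable to $|z_j|^{2a_j}\prod_{i\ne j}|z_i|^{2a_i-2}$. Its integral is bounded independently of $t$.

*Step 2: proof of (i) and (ii).* Write $\varpi=t^kx$ with $x(0)\neq0$. Step 1 and (H1) force $k=0$ and $\varpi(0)\in\mathsf W_n$. This proves (i).

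The Hodge types $(p,q)$ of the limit satisfy $p,q\ge0$. Therefore
$$N\varpi(0)\in F^{n-1}\cap\mathsf W_{n-2}=0.$$
So $\theta\varpi$ has no pole. Since $\langle\theta x,\varpi\rangle=-\langle x,\theta\varpi\rangle$ for $x\in\bar E^1_{\bar\chi}$, we get (ii).

*Step 3: proof of (iii).* We may make a finite base change of $C$. By semistable reduction, $\mathcal Y'|_{C\setminus0}$ then has a projective semistable model $V\to C$ with a morphism to $\mathcal Y$.

By Lemma 3.3, (2) sends sections of $\epsilon_*(\Omega^{\log}\otimes\omega)$ to sections of $\Omega^1_{V/C}(\log)$. So each class in $H$ gives a section of $R^{n-1}\tilde g_*\Omega^1_{V/C}(\log)$ that is regular at $0$. Now apply (H2). ∎

### 3.5. Positivity

Put $\mathcal G=\bar E^1_{\bar\chi}|_S$. In the Higgs bundle of $\bigwedge^2\mathbb V$, consider the direct summand
$$\bar E^0_{\bar\chi}\wedge\bar E^1_{\bar\chi}\ \cong\ \bar E^0_{\bar\chi}\otimes\bar E^1_{\bar\chi}.$$
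It is killed by the Higgs field, because $\theta\bar E^0=0$ and $\bar E^0_{\bar\chi}$ has rank one. By (H3) its dual is nef on $\bar S$. By Lemma 3.4(i), $\bar E^0_{\bar\chi}$ is trivial on $S$. Hence $\mathcal G^\vee$ is nef on every complete curve in $S$. Together with Lemma 3.4(ii) and (iii), this proves Theorem 2.2. ∎

## 4. Property (★) implies klt type

### 4.1. Valuations of forms

Let $W$ be a normal affine variety of dimension $d\ge1$. Put $K=\mathbb C(W)$ and $\omega_K=\Omega^d_{K/\mathbb C}$.

Let $v$ be a divisorial valuation of a finitely generated extension $K'$ of $K$, and suppose that $v$ is nontrivial on $K$. Then $v|_K$ is divisorial, say along a divisor $E$. Choose a uniformizer $t_1$ for $E$ and lifts $t_2,\dots,t_d$ of a transcendence basis of $\mathbb C(E)$. Put
$$\sigma_E=\frac{dt_1}{t_1}\wedge dt_2\wedge\dots\wedge dt_d,\qquad v(\phi\,\sigma_E^k):=v(\phi)\quad(\phi\in K',\ k\in\mathbb Z).$$
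The definition is independent of the choices, because $\sigma_E$ generates the logarithmic top forms at the generic point of $E$.

The pull-back of $\sigma_E$ has a logarithmic pole with nonzero residue along the divisor of $v$. So a form $\alpha\in K'\otimes\omega_K$ has at most a logarithmic pole there exactly when $v(\alpha)\ge0$. It is regular there exactly when $v(\alpha)>0$.

**Lemma 4.1.** *Let $S\to W$ be a dominant morphism from a smooth variety, and let $0\ne c\in\mathcal O(W)$. There is $\delta>0$ with the following property. If $v$ as above is centred on $S$, and $\alpha\in\mathbb C(S)\otimes\omega_K$ is a regular $d$-form at its centre, then $v(\alpha)>0$ and $v(\alpha)\ge\delta\,v(c)$.*

*Proof.* We have just seen that $v(\alpha)>0$. After blowing up $S$, we may assume that $\operatorname{div}(c)$ has simple normal crossing support. At the centre write $c=u\prod z_i^{b_i}$, where $u$ is a unit, $b_i>0$, and the $z_i$ are local coordinates vanishing on the centre.

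Since $\dim W=d$, we have $dc\wedge\alpha=0$. Contracting with $\partial_i=\partial/\partial z_i$ gives
$$\frac{\partial_ic}{c}\,\alpha=\frac{dc}{c}\wedge\iota_{\partial_i}\alpha.$$
The right side has at most a logarithmic pole along $v$, and $v(\partial_ic/c)=-v(z_i)$. Hence $v(\alpha)\ge v(z_i)$ for each $i$. So $v(c)\le(\sum b_i)\,v(\alpha)$, and $\sum b_i$ is bounded on $S$. ∎

### 4.2. The klt criterion

**Proposition 4.2.** *Let a connected reductive group $G$ act on a normal affine variety $Z$, with quotient $q:Z\to W=\operatorname{Spec}\mathcal O(Z)^G$. Assume that no proper closed $G$-stable subset of $Z$ dominates $W$. Suppose there are morphisms*
$$\mu:Z\to U,\qquad r:U\to T,\qquad \nu:W\to T$$
*with $r\mu=\nu q$, where $U$ is locally (★) and $\nu$ is a branch. Then $(W,\Delta)$ is klt for some effective ℚ-divisor $\Delta$.*

*Proof.* We may assume $d=\dim W\ge1$. Choose a smooth open subset $W^\circ$, with complement of codimension at least 2, on which $\nu^*\Omega_T\to\Omega_W$ is surjective. The kernel of this map is torsion. Put
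$$R=\bigoplus_{k\ge0}\Gamma(q^{-1}W^\circ,q^*\omega_{W^\circ}^{-k}).$$
This is a rational $G$-module, and $R^G=\bigoplus_k\Gamma(W^\circ,\omega_{W^\circ}^{-k})$.

Call a divisorial valuation of $\mathbb C(Z)$ *admissible* if it is $G$-invariant, centred on $Z$, and nontrivial on $K$.

**Step 1.** *There are finitely many homogeneous $\tau_i\in R$ of positive degree such that every admissible $v$ satisfies $v(\tau_i)<0$ for some $i$.*

Cover $Z$ by finitely many étale maps $Z_j\to Z$ from affine varieties, such that $\mu$ lifts on each to an étale chart of $U$ having (★). For each $j$ take the data $\rho:S\to Z_j$, $\mathcal G$, $a$, $b$. We suppress the index $j$ on these. Let $S^\circ$ be the preimage of $W^\circ$.

Compose $a$ with the pull-back from $T$. Since $\mathcal G$ is torsion-free, on $S^\circ$ this map factors through the pull-back of $\Omega_{W^\circ}$. So the pull-back of $\omega_{W^\circ}$ maps to $\bigwedge^d\mathcal G$. This map is nonzero, because its composite with $\bigwedge^db$ is the pull-back of $d$-forms.

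After blowing up $S$, the saturation of the image is a line subbundle $\mathcal L\subset\bigwedge^d\mathcal G$ on all of $S$. Regard $\mathcal L$ as a subsheaf of $\mathbb C(S)\otimes\omega_K$. Then:

1. $\mathcal L^{-1}$ is nef over $Z_j$, being a quotient of $\bigwedge^d\mathcal G^\vee$.
2. On $S^\circ$, the sheaf $\mathcal L^{-1}$ is contained in the pull-back of $\omega_{W^\circ}^{-1}$.
3. Local sections of $\mathcal L$ are regular $d$-forms on $S$, as one sees by applying $\bigwedge^db$.

Since $S$ is generically finite over an affine variety, every line bundle on it has a nonzero section. So there is an effective divisor $F$ with $-F$ ample, and a nonzero function on $S$ with divisor at least $F$. This function is algebraic over $\mathbb C(Z)$, so it divides a nonzero element of $\mathcal O(Z)$. Taking a product over $j$, we get $0\neq\phi\in\mathcal O(Z)$ with $\operatorname{div}_S(\phi)\ge F$ for all $j$.

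By the hypothesis on $G$-stable subsets, the ideal generated by the translates of $\phi$ contains some $0\ne c\in\mathcal O(W)$. Thus every admissible $v$ satisfies $v(\phi)\le v(c)$.

An admissible $v$ extends to a divisorial valuation centred on one of the varieties $S$. Write $v(\mathcal L)$ for its value on a local generator of $\mathcal L$. By property 3 and Lemma 4.1, there is $\delta>0$, independent of $v$, with
$$v(\mathcal L)>0,\qquad v(\mathcal L)\ge\delta\, v(c)\ge\delta\, v(F).$$

Fix an integer $k>1/\delta$. A local generator of $\mathcal L^{-k}(-F)$ has value $-k\,v(\mathcal L)+v(F)<0$. This line bundle is ample by property 1, so some power of it is generated by finitely many sections. For each $v$, one of these sections $\tau$ has $v(\tau)<0$.

It remains to descend these sections to $Z$. By property 2, $\tau$ is a regular section of the pull-back of a power of $\omega_{W^\circ}^{-1}$ on $S^\circ$. Consider its characteristic polynomial over $\mathbb C(Z_j)$. Since $\rho$ is proper and $Z_j$ is normal, the coefficients are regular over $W^\circ$. By flat base change they lie in $\mathcal O(Z_j)\otimes_{\mathcal O(Z)}R$.

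If $v(\tau)<0$, then some non-leading coefficient has negative value. Write all non-leading coefficients as $\mathcal O(Z_j)$-linear combinations of homogeneous elements of $R$ of the same degree. The finitely many elements that occur are the required $\tau_i$.

**Step 2.** *There are finitely many homogeneous $u_i\in R^G$ of positive degree such that every divisorial valuation $w$ of $K$ centred on $W$ satisfies $w(u_i)<0$ for some $i$.*

Let $R'\subset R$ be the $\mathcal O(Z)$-algebra generated by the $G$-translates of the $\tau_i$. Both $R'$ and $R'^G$ are finitely generated.

The ring $R'^G$ has nonzero elements of positive degree. Indeed, trivialize the canonical bundle on a principal open subset $W_1\subset W^\circ$. A nonzero graded piece of $R'$ then localizes to a nonzero $G$-stable ideal on $q^{-1}W_1$. By hypothesis this ideal contains a nonzero function from $W_1$, and we clear denominators.

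Let $u_i$ be homogeneous generators of $R'^G$ over $\mathcal O(W)$, of positive degree. Given $w$, let $u$ be one that minimizes $w(u_i)/\deg u_i$. Put
$$A_1=R'[u^{-1}]_0\subset\mathbb C(Z).$$
By the choice of $u$, the ring $A_1^G$ lies in the valuation ring $\mathcal O_w$. Let $A_2=\mathcal O_w\cdot A_1$. It is a quotient of $\mathcal O_w\otimes_{\mathbb C}A_1$, so reductivity gives $A_2^G=\mathcal O_w$. Hence a uniformizer $t$ of $w$ is not a unit in $A_2$.

A minimal prime over $t$ in the normalization of $A_2$ defines a divisorial valuation $v$ of $\mathbb C(Z)$. After scaling, $v$ extends $w$. It is nonnegative on $A_1\supset\mathcal O(Z)$. It is $G$-invariant, because the connected group $G$ fixes each of the finitely many such primes. So $v$ is admissible.

By Step 1, $v(\tau_i)<0$ for some $i$. Since $\tau_i^{\deg u}/u^{\deg\tau_i}\in A_1$, we get $w(u)=v(u)<0$.

**Step 3.** *Construction of $\Delta$.* Replace the $u_i$ by powers of a common degree $k\ge2$, and let $u$ be a general linear combination of them. On a log resolution $W'\to W$ of this linear system,
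$$\operatorname{div}_{W'}(u)=k\Delta_0+H',$$
where $k\Delta_0$ is the fixed part, $H'$ is smooth, and the union of their supports has simple normal crossings.

Let $E\subset W'$ be a prime divisor and $w=\operatorname{ord}_E$. Its coefficient in $\Delta_0$ is $1+\min_iw(u_i)/k$, which is less than 1 by Step 2.

Put $\Delta=\operatorname{div}_W(u)/k$. It is effective, because $u$ is regular on $W^\circ$. We have $k(K_W+\Delta)\sim0$, and the pull-back of $K_W+\Delta$ is $K_{W'}+\Delta_0+H'/k$. So $(W,\Delta)$ is klt. ∎

## 5. Property (★) implies ℚ-factoriality

**Lemma 5.1.** *Let $\rho:S\to V$ be projective, surjective and generically finite, with $S$ smooth and $V$ normal. Let $\mathcal E$ be a vector bundle on $S$ whose dual is nef over $V$. A rational section of $\mathcal E$ that is regular over the complement of a closed subset of codimension at least 2 in $V$ is regular.*

*Proof.* After blowing up $S$, a nonzero section spans a line subbundle $\mathcal O(P)\subset\mathcal E$, where $P$ is its divisor. Then $-P$ is nef over $V$, and the push-forward of $P$ to the Stein factorization is effective. The negativity lemma [KM, 3.39] gives $P\ge0$. ∎

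**Proposition 5.2.** *Let $U$ be locally (★), and suppose that a composite $W\to U\to T$ is a branch. Then $W$ is klt and ℚ-factorial.*

*Proof.* Both conclusions descend from an étale cover. So we may assume that $W$ is affine and that we have data $\rho:S\to W$, $\mathcal G$, $a$, $b$ as in (★). Proposition 4.2 with $G$ trivial gives a klt pair $(W,\Delta)$. It remains to prove ℚ-factoriality, since $W$ itself is then klt.

Choose $W^\circ$ as in §4.2. As there, $a$ induces a derivation $\partial$ from $\mathbb C(W)$ to the rational sections of $\mathcal G$, with $b\partial=d$. It sends functions regular on an open subset of $W^\circ$ to sections regular over that subset.

Let $D$ be a Weil divisor on $W$. Since $(W,\Delta)$ is klt, the algebras $\bigoplus_{k\ge0}\mathcal O_W(\pm kD)$ are finitely generated [BCHM]. Their Proj gives small normal modifications $W_\pm\to W$ [KM, 6.2], which are isomorphisms over $W^\circ$. If $D_\pm$ denote the strict transforms of $D$, then $D_+$ and $-D_-$ are relatively ample. Replace $D$ by a multiple so that both are Cartier. Blow up $S$ so that there are morphisms $\rho_\pm:S\to W_\pm$.

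Let $g_i$ be local equations of $D_-$ on an open cover $\{V_i\}$ of $W_-$. Write $\partial\log g=(\partial g)/g$. By Lemma 5.1, the sections $\partial\log(g_i/g_j)$ are regular over $V_i\cap V_j$. So the sheaves
$$\mathcal G\oplus\mathcal O_S\cdot(\partial\log g_i,1)\ \subset\ (\mathcal G\otimes\mathbb C(S))\oplus\mathbb C(S)$$
glue to an extension $0\to\mathcal G\to\mathcal E\to\mathcal O_S\to0$. The dual of $\mathcal E$ is nef over $W$, and hence over $W_+$.

Let $h$ be a local equation of $D_+$ on an open subset $V\subset W_+$. The rational section $(\partial\log h,1)$ of $\mathcal E$ is regular over $V\cap W^\circ$, because $h/g_i$ is a unit on $V\cap V_i\cap W^\circ$. By Lemma 5.1 it is regular over all of $V$.

It follows that $\partial\log(h/g_i)$ is a regular section of $\mathcal G$ on $\rho_+^{-1}V\cap\rho_-^{-1}V_i$. Applying $b$, we see that $d\log(h/g_i)$ is a regular 1-form there. So $h/g_i$ is a unit there, and
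$$\rho_+^*D_+=\rho_-^*D_-.$$

Suppose that $W_+\to W$ contracts a curve. On a complete curve in $S$ dominating it, the left side has positive degree and the right side has nonpositive degree. This is impossible. So $W_+\to W$ is finite and birational, hence an isomorphism, and $D$ is Cartier. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Combine Theorem 2.2 and Proposition 5.2. ∎

**Proof of Theorem B.** We may assume that $W$ is affine and maps into an affine open subset $M_0\subset M$. The K-moduli stack is a quotient by $G=\mathrm{GL}_N$, obtained by framing a very ample pluri-anticanonical system. Since $M$ is a good moduli space, the part of the stack over $M_0$ is $[U/G]$, with $U$ affine and $\mathcal O(U)^G=\mathcal O(M_0)$. By Theorem 2.2, $U$ is locally (★).

The ring of invariants of $U\times_{M_0}W$ is $\mathcal O(W)$. Choose a minimal closed $G$-stable subset $Z_1\subset U\times_{M_0}W$ that dominates $W$, with its reduced structure. It is irreducible because $G$ is connected. Reductivity gives $\mathcal O(Z_1)^G=\mathcal O(W)$.

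Let $Z$ be the normalization of $Z_1$. By minimality, the non-normal locus of $Z_1$ does not dominate $W$. So the finite extension $\mathcal O(W)\subset\mathcal O(Z)^G$ is birational. It is an equality because $W$ is normal. Again by minimality, no proper closed $G$-stable subset of $Z$ dominates $W$.

Proposition 4.2 now applies, with $r$ the composite $U\to M\to T$. The underlying variety of a klt pair has rational singularities [KM, 5.22]. ∎

**Proof of Corollary C.** The cone $x^3+y^3+z^3=0$ is normal and its vertex is not a rational singularity. Both properties depend only on the singularity type. Suppose a representative of this type is a retract of an open subset of $M$, or of a smooth chart of one of the stacks. Apply Theorem B or A to a normal neighbourhood $W$ of the marked point, with $T$ the retract. (The proof of Theorem B works unchanged for open subsets of $M$.) Then $W$ has rational singularities, a contradiction.

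If the type of $xy=zw$ appeared on $\mathcal F$ or $\mathcal C$, this cone would be (★) at its vertex, by Theorem 2.2 and Lemma 2.1. Proposition 5.2 would make it ℚ-factorial near the vertex. But the divisor $x=z=0$ is not ℚ-Cartier there. ∎
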